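# Ionization by Black-Body Radiation at Arbitrary Coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** An atom immersed in black-body radiation is expected to lose an electron, however low the temperature. We prove this for $N$ nonrelativistic electrons with Coulomb interactions, minimally coupled to the quantized electromagnetic field, at every positive temperature and every nonzero charge. The coupling carries an ultraviolet cutoff and a spatial cutoff, which may decay as slowly as $(\log|x|)^{-2}$.

More precisely, for every normal initial state, the probability of finding all electrons in a given bounded region tends to zero as $t\to\pm\infty$. In particular, there is no normal stationary state. No Fermi Golden Rule condition is assumed.

## I. Introduction

The partition function of a hydrogen atom diverges, a difficulty already discussed by Fermi [9, 1924]. Its dynamical counterpart, ionization by thermal radiation, was measured on Rydberg atoms by Spencer, Vaidyanathan, Kleppner, and Ducas [22, 1982]. The mechanism is the photoelectric effect: Planck's distribution contains photons above any ionization threshold. At every positive temperature, and for every $R<\infty$, one therefore expects that

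$$\mathrm{Prob}\{\text{at time } t \text{ all electrons are within distance } R \text{ of the origin}\}\ \longrightarrow\ 0 . \tag{I.1}$$

A consequence of (I.1), the absence of normal stationary states, was proved for simplified atoms at small coupling by Fröhlich and Merkli [12], Fröhlich, Merkli, and Sigal [13], and Hasler and Siebert [15]. Here we prove (I.1) itself. The main features of the result are these.

- **Any coupling and temperature.** Nothing is assumed small, and no transition rate is assumed to be positive.
- **Realistic atoms.** The result covers hydrogen, as well as atoms and molecules with any number of electrons and fixed nuclei. The electrons are minimally coupled, without dipole approximation.
- **A true limit.** The absence of stationary states does not by itself give (I.1). We obtain the limit, without time averaging, for all normal states.
- **Photon clouds as the tool.** Bach, Klopp, and Zenk [4] base their treatment of the photoelectric effect on the fact that the commutator of the interaction with a freely evolving photon cloud is integrable in time. A cloud can thus be sent in from infinity, and its effect on the atom can be computed. We use this idea with coherent clouds, and compute their effect in a limit of high frequency rather than of small coupling. The clouds are auxiliary: the physical radiation is purely thermal.

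Sections I.1 and I.2 contain the model and the result. The proof is given in Section II and rests on estimates derived in Section III. Appendix A constructs the dynamics, and Appendix B contains an oscillatory integral estimate.

### I.1 Mathematical Model for Thermal Ionization

#### I.1.1 The Atom

Let $\mathcal H_{el}=L^2(\mathbb R^{3N})$, with $x=(x_1,\dots,x_N)$ and $p=-i\nabla_x$. Points of $\mathbb R^3$ are denoted by $y$, and $\langle x\rangle=(1+|x|^2)^{1/2}$. The electron mass is $1/2$.

**Hypothesis 1.** *The potential $V(x)$ is real and infinitesimally $p^2$-bounded.*

The main example is

$$V=-\sum_{j,l}\frac{Z_l}{|x_j-R_l|}+\sum_{i<j}\frac1{|x_i-x_j|}.$$

We impose no statistics and include no Zeeman term. States of fermions with spin are covered by tracing out the spin.

#### I.1.2 Thermal Photons

Fix $0<\beta<\infty$. Let

$$\mathfrak h=\{f\in L^2(\mathbb R^3;\mathbb C^3): k\cdot f(k)=0\},\qquad \mathfrak h_0=\mathfrak h\cap C_0^\infty(\mathbb R^3\setminus\{0\}).$$

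Let $\mathcal F$ be the bosonic Fock space over $\mathfrak h\oplus\mathfrak h$, with vacuum $\Omega$. With $n_\beta=(e^{\beta|k|}-1)^{-1}$, set

$$\Phi(f)=2^{-1/2}(a^*+a)\big(\sqrt{1+n_\beta}\,f\oplus\sqrt{n_\beta}\,\bar f\big),\qquad W(f)=e^{i\Phi(f)},$$

$$L_f=d\Gamma(|k|\oplus-|k|),\qquad M_f=d\Gamma(\langle k\rangle\oplus\langle k\rangle).$$

We use the following properties of this Araki–Woods representation [2], [7, Ch. 17]. The von Neumann algebra $\mathfrak M_f$ generated by the $W(f)$, $f\in\mathfrak h_0$, is a factor. The vector $\Omega$ is cyclic and separating, with modular operator $e^{-\beta L_f}$. In particular,

$$\|e^{-\beta L_f/2}X\Omega\|=\|X^*\Omega\|,\qquad X\in\mathfrak M_f . \tag{I.2}$$

The commutant $\mathfrak M_f'$ is generated by the Weyl operators $W'(f)$ obtained by exchanging $n_\beta$ and $1+n_\beta$. Writing $f_t=e^{-it|k|}f$, we have $e^{-itL_f}W(f)e^{itL_f}=W(f_t)$.

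#### I.1.3 The Atom-Photon System

The observables form the algebra $\mathfrak M=\mathcal B(\mathcal H_{el})\bar\otimes\mathfrak M_f$ on $\mathcal H=\mathcal H_{el}\otimes\mathcal F$. The vector potential is

$$A_\alpha(y)=\Phi(G_{y,\alpha}),\qquad G_{y,\alpha}(k)=\lambda\,\kappa(k)\,|k|^{-1/2}e^{-ik\cdot y}P(k)e_\alpha ,$$

where $P(k)$ projects onto $k^\perp$ and $\lambda$ is the coupling constant. We set

$$\pi_j=p_j+\chi(x_j)A(x_j),\qquad K=\sum_{j=1}^N\pi_j^2+V,\qquad L=K+L_f . \tag{I.3}$$

**Hypothesis 2.** *The constant $\lambda$ is real and nonzero. The function $\kappa$ is a real, radial Schwartz function without zeros. The function $\chi$ is smooth and strictly positive, with bounded derivatives, and*

$$\chi(y)+|\nabla\chi(y)|\le C\,\big(\log(2+|y|)\big)^{-2}.$$

Thus $\kappa$ may be a Gaussian, and $\chi$ may equal $1$ on an arbitrarily large ball.

#### I.1.4 Selfadjointness and Dynamics

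Let $\mathcal D$ and $\mathcal Q$ be the operator domain and the form domain of $p^2+M_f$. In Appendix A we show that $L$ is essentially selfadjoint on $\mathcal D$, that $e^{itL}$ restricts to a strongly continuous group on $\mathcal D$, and that

$$|L|\le C(p^2+M_f+1),\qquad e^{itL}e^{-itL_f}\in\mathfrak M . \tag{I.4}$$

Hence $\tau_t(B)=e^{itL}Be^{-itL}$ is a group of automorphisms of $\mathfrak M$. The admissible initial states are the normal states on $\mathfrak M$, that is, those given by density matrices on $\mathcal H$. They describe an atom in any state, together with radiation that is thermal far away.

### I.2 Main Result and Discussion

#### I.2.1 Charge transported to Infinity

Let $F_R$ be the projection onto $\{|x|\ge R\}$. Following [4], we define the least transported charge of a normal state $\rho$ by

$$Q^{\inf}(\rho)=\liminf_{R\to\infty}\ \liminf_{t\to\infty}\ \rho(\tau_t(F_R)).$$

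For $N=1$ it measures the probability that the electron escapes. For general $N$ it measures the probability that the atom does not remain intact.

#### I.2.2 Coherent Photon Clouds

For $f\in\mathfrak h_0$, the cloud $W(f_t)$ shifts the vector potential by a classical wave:

$$W(f_t)^*A(y)W(f_t)=A(y)+u_f(t,y),$$

$$u_f(t,y)=\mathrm{Re}\int i\lambda\kappa(k)|k|^{-1/2}f(k)\,e^{ik\cdot y-i|k|t}\,dk .\tag{I.5}$$

Since $\lambda\kappa$ has no zeros, every transversal wave with Fourier amplitude in $\mathfrak h_0$ arises in this way. The analogue of the incoming cloud of [4] is

$$W_t(f)=\tau_t(W(f_t)).$$

We shall see that it has limits $W_\pm(f)$ as $t\to\pm\infty$.

#### I.2.3 Thermal Ionization

**Theorem I.1.** *Assume Hypotheses 1–2, and let $0<\beta<\infty$. Then, for every normal state $\rho$ on $\mathfrak M$ and every $R<\infty$,*

$$\lim_{t\to\pm\infty}\rho\big(\tau_t(1-F_R)\big)=0 . \tag{I.6}$$

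*In particular, $Q^{\inf}(\rho)=1$, and $\tau$ has no normal invariant state. Moreover, the standard Liouvillian $\mathcal L$ of $\tau$ satisfies $e^{it\mathcal L}\to0$ weakly as $|t|\to\infty$, so it has no eigenvalues.*

#### I.2.4 The Limit of High Frequencies

The outline of the proof is as follows. Whatever stays near the nucleus for arbitrarily long times gives rise to an operator of finite Gibbs weight that commutes with all incoming and outgoing clouds. We show that such an operator is zero.

The difficulty is that free waves have frequencies and wave vectors on the light cone only. To first order, they cannot detect a nonradiating motion of the charges. We therefore take two limits.

1. A beam of high frequency acts on an electron through its intensity, as a scalar potential. The potentials so obtained span those with spacelike Fourier support.
2. A strong potential that oscillates rapidly in space acts through the square of its envelope. This envelope can be an arbitrary test function of space and time.

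The asymptotic clouds consequently resolve the positions of the electrons at a sharp time.

#### I.2.5 Comparison to other Results and Methods

The closest earlier works are [12, 13, 15]. They consider one electron, linearly coupled to a scalar field, and use positive commutators to exclude the eigenvalue zero of the Liouvillian. They require a small coupling constant and a Fermi Golden Rule condition. The atom in [12] is idealized, and the coupling in [13] is regularized in the atomic variables. In [15] the potential is smooth and compactly supported, and the coupling has a spatial cutoff. To our knowledge, (I.6) has not been proved before for minimally coupled Coulomb systems, even at small coupling. For confined systems one expects return to equilibrium instead; see [3, 8, 17].

Besides the clouds of [4], several ingredients have antecedents.

- Asymptotic fields go back to Høegh-Krohn [16]. See [11] for nonrelativistic electrodynamics and [21] for positive temperature.
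- The action of light through its intensity is the effect of Kapitza and Dirac [18].
- The relation between light rays and spacelike frequencies is familiar from inverse scattering [23].
- The corrector in Lemma III.6 is a standard device of homogenization [5].
- Lemma III.1 is a form of the passivity of equilibrium states [19], proved by interpolation in the spirit of [1].

We do not treat $\chi\equiv1$. A nonrelativistic electron may travel along with a wave front, and without a cutoff our bound on the commutator is not integrable in time. We obtain no rate in (I.6). For $N\ge2$, we do not claim that every electron escapes.

## II. Asymptotic Clouds and Ionization

Throughout, $\psi_t=e^{-itL}(v\otimes\Omega)$ with a normalized $v\in C_0^\infty(\mathbb R^{3N})$. The vectors $B'(v\otimes\Omega)$, $B'\in\mathfrak M'=1\otimes\mathfrak M_f'$, form a total set. A bounded net in $\mathfrak M$ therefore converges strongly as soon as it converges on the vectors $v\otimes\Omega$.

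We use three facts, which are proved in Section III. First, by Lemma III.2,

$$\|\pi\psi_t\|^2\le C\log(2+|t|). \tag{II.1}$$

Second, by Lemma III.3, if $\zeta\in C_0^\infty(\mathbb R^{3N})$ is real and $B_l\in\mathfrak M$ is a bounded sequence tending strongly to zero, then

$$\lim_{l\to\infty}\ \sup_t\|B_l\,\zeta\psi_t\|=0. \tag{II.2}$$

The third fact, (II.8), is stated after the asymptotic clouds have been constructed.

On $\mathcal D$, Eq. (I.5) and $\operatorname{div}u_f=0$ give

$$Y_f(t):=W(f_t)^*KW(f_t)-K=\sum_j\Big(2\chi u_f\cdot\pi_j-i\nabla\chi\cdot u_f+\chi^2|u_f|^2\Big)(t,x_j). \tag{II.3}$$

For a perturbation $Y(t)$, let $\mathcal U_Y(t,s)$ be the propagator of $L+Y(t)$, and put $S_Y(t,s)=e^{itL}\mathcal U_Y(t,s)e^{-isL}$. For $Y=Y_f$, differentiation shows that

$$\mathcal U_{Y_f}(t,s)=W(f_t)^*e^{-i(t-s)L}W(f_s),\qquad S_{Y_f}(t,s)=W_t(f)^*W_s(f). \tag{II.4}$$

**Lemma II.1.** *For $f\in\mathfrak h_0$, the strong limits $W_\pm(f)=\lim_{t\to\pm\infty}W_t(f)$ exist and are unitary elements of $\mathfrak M$. They satisfy $\tau_s(W_\pm(f))=W_\pm(f_{-s})$, and*

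$$W_\pm(f_t)-W(f_t)\to0\quad\text{strongly, together with its adjoint, as }t\to\pm\infty . \tag{II.5}$$

*Proof.* Let $m(t)=\langle t\rangle^{-1}(\log(2+|t|))^{-2}$. By stationary phase, $|u_f(t,y)|\le C\langle t\rangle^{-1}$, and $u_f$ decays rapidly in $t$ on $\{|y|\le|t|/2\}$. Hypothesis 2 and (II.3) thus yield

$$\|Y_f(t)\psi\|\le C\,m(t)\big(\|\pi\psi\|+\|\psi\|\big). \tag{II.6}$$

As in [4], the free field energy drops out of the derivative of the cloud:

$$\partial_tW_t(f)\psi_0=i\,e^{itL}[K,W(f_t)]\psi_t=i\,e^{itL}W(f_t)Y_f(t)\psi_t .$$

Hence

$$\|(W_t(f)-W_s(f))\psi_0\|\le\int_s^t\|Y_f(r)\psi_r\|\,dr. \tag{II.7}$$

By (II.1) and (II.6), the integrand is at most $Cm(r)\sqrt{\log(2+|r|)}$, which is integrable. So the limits exist. They are unitary because $W_t(f)^*=W_t(-f)$ also converges.

Covariance follows from $\tau_s(W_t(f))=W_{t+s}(f_{-s})$. Finally,

$$\|(W_+(f_t)-W(f_t))\psi_0\|\le C\int_0^\infty m(t+r)\sqrt{\log(2+r)}\,dr\to0\qquad(t\to+\infty).$$

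The adjoint and the other sign are treated in the same way. ∎

Let $\mathfrak A$ be the von Neumann algebra generated by all $W_+(f)$ and $W_-(f)$, and let $\mathfrak N=\mathfrak M\cap\mathfrak A'$. Both algebras are $\tau$-invariant. The third fact, proved in Lemma III.6, is

$$\sum_{j=1}^NF(x_j)\in\mathfrak A\qquad\text{for all }F\in C_0^\infty(\mathbb R^3). \tag{II.8}$$

Countably many of these functions separate unordered configurations. So $\mathfrak A$ contains every bounded symmetric function of $x$.

**Lemma II.2.** *Every $B\in\mathfrak N$ has the form $B_{el}\otimes1$, where $B_{el}$ commutes with the simultaneous translations of all electrons. If $B\ne0$, there is a $v\in C_0^\infty(\mathbb R^{3N})$ such that $B_{el}v$ is nonzero, has compact support, and lies in $H^1$.*

*Proof.* For a real smooth vector field $b$ on $\mathbb R^3$, bounded with its derivatives, let

$$D_b=\sum_j\big(b(x_j)\cdot\pi_j+\pi_j\cdot b(x_j)\big).$$

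This operator is bounded from $\mathcal Q$ to $\mathcal H$. We first show that

$$\langle\psi',BD_b\psi\rangle=\langle D_b\psi',B\psi\rangle,\qquad \psi,\psi'\in\mathcal Q,\quad B\in\mathfrak N. \tag{II.9}$$

*Gradient fields.* Let $b=\nabla F$ with real $F\in C_0^\infty$, and let $\hat F=\sum_jF(x_j)$. Then $D_b=i[L,\hat F]$ on $\mathcal D$. After smoothing $B$ in time with $\tau$, we may assume that $B$ preserves the domain of $L$ and that $\dot B=[L,B]$ belongs to $\mathfrak N$. Both $B$ and $\dot B$ commute with $\hat F$. For $\psi,\psi'\in\mathcal D$ we therefore have

$$\langle\psi',BL\hat F\psi\rangle=\langle\hat FL\psi',B\psi\rangle-\langle\hat F\psi',\dot B\psi\rangle,$$

$$\langle\psi',B\hat FL\psi\rangle=\langle L\hat F\psi',B\psi\rangle-\langle\hat F\psi',\dot B\psi\rangle .$$

Subtraction gives (II.9). The identity extends to $\mathcal Q$ and survives the removal of the smoothing.

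*General fields.* Let $O_1,\dots,O_N\subset\mathbb R^3$ be open balls with disjoint closures. Let $\mathcal O$ be the set of configurations with one electron in each ball. Choose real $\eta_i\in C_0^\infty(\mathbb R^3)$ equal to $1$ on $O_i$ and to $0$ on the other balls, and set

$$D_{i\alpha}=D_{\nabla(y^\alpha\eta_i)},\qquad b_{i\alpha}=\sum_j(\eta_ib^\alpha)(x_j).$$

On $\mathcal O$, the operator $D_{i\alpha}$ is twice the $\alpha$-component of the kinetic momentum of the electron in $O_i$. Consequently,

$$D_b=\tfrac12\sum_{i,\alpha}(b_{i\alpha}D_{i\alpha}+D_{i\alpha}b_{i\alpha})\qquad\text{on }\mathcal O .$$

Since $B$ commutes with $b_{i\alpha}$ and with $1_{\mathcal O}$, Eq. (II.9) holds whenever $\psi$ is supported in $\mathcal O$. Finite sums of such vectors are dense in $\mathcal Q$, because the sets $\{x_i=x_j\}$ have codimension three. This proves (II.9).

*The field algebra.* The operator $Y_f(t)$ is the sum of $D_{\chi u_f(t)}$ and a bounded symmetric function. Apply (II.9) to $\tau_{-t}(B)\in\mathfrak N$. It shows that

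$$\langle S_{Y_f}(t,0)\psi',\,B\,S_{Y_f}(t,0)\psi\rangle$$

is constant in $t$ for $\psi,\psi'\in\mathcal D$. Thus $B$ commutes with $S_{Y_f}(t,0)=W_t(f)^*W(f)$. Letting $t\to\infty$, we find that $B$ commutes with $W_+(f)^*W(f)$, and hence with $W(f)$. Since $\mathfrak M_f$ is a factor, $B=B_{el}\otimes1$.

*The electrons.* Take $\psi=v\otimes\Omega$ and $\psi'=v'\otimes\Omega$ in (II.9). As $\langle\Omega,A(y)\Omega\rangle=0$, we obtain the same identity for $B_{el}$, with $p_j$ in place of $\pi_j$. Constant fields $b$ give translation invariance.

If $B\ne0$, then $B_{el}v\ne0$ for some $\mathcal O$ and some $v\in C_0^\infty(\mathcal O)$. The support of $B_{el}v$ is a compact subset of $\mathcal O$, since $B$ commutes with symmetric functions. The identities for the $D_{i\alpha}$ show that all first derivatives of $B_{el}v$ are square integrable. ∎

Although there will be no Gibbs state, there is a Gibbs weight. We use the following theorem of Connes [6]; see also [24, Sect. IX.3].

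> Let $\rho'$ be a faithful normal state on $\mathfrak M'$. Let $T$ be a positive, injective, selfadjoint operator such that $T^{it}B'T^{-it}=\sigma^{\rho'}_{-t}(B')$ for all $B'\in\mathfrak M'$. Then $T$ is the spatial derivative $d\mu/d\rho'$ of a faithful normal semifinite weight $\mu$ on $\mathfrak M$, and $\sigma_t^\mu=\operatorname{Ad}T^{it}$.

By (I.4), the theorem applies to $T=e^{-\beta L}$ and the vector state of $\Omega$ on $\mathfrak M_f'$. Thus $\sigma^\mu_t=\tau_{-\beta t}$. By the definition of the spatial derivative,

$$\mu(|v\rangle\langle v|\otimes1)=\|e^{-\beta L/2}(v\otimes\Omega)\|^2\qquad\text{whenever the left side is finite.} \tag{II.10}$$

Let $\mathfrak n=\{B\in\mathfrak M:\mu(B^*B)<\infty\}$.

**Lemma II.3.** $\mathfrak N\cap\mathfrak n=\{0\}$.

*Proof.* Let $0\ne B\in\mathfrak N$, and apply Lemma II.2 to $B^*$. We obtain a normalized $v\in C_0^\infty$ with $0\ne w=B_{el}^*v\in H^1$. Let $v_l$ be translates of $v$ with disjoint supports. Then $w_l=B_{el}^*v_l$ are the corresponding translates of $w$, and

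$$B_{el}^*B_{el}\ge\sum_l|w_l\rangle\langle w_l| .$$

By (I.4), the expectation of $|L|$ in $w_l\otimes\Omega$ is bounded uniformly in $l$. Jensen's inequality and (II.10) give $\mu(|w_l\rangle\langle w_l|\otimes1)\ge c>0$. Therefore $\mu(B^*B)=\infty$. ∎

Let $\Lambda:\mathfrak n\to\mathcal H_\mu$ be the GNS map of $\mu$, and let $J$ be its modular conjugation. The standard Liouvillian is given by $e^{it\mathcal L}\Lambda(B)=\Lambda(\tau_t(B))$.

**Theorem II.4.** *As $|t|\to\infty$, we have $e^{it\mathcal L}\to0$ weakly, and $\tau_t(B)\to0$ $\sigma$-weakly for every $B\in\mathfrak n$.*

*Proof.* Let $\gamma$ be a normalized Gaussian, and let $\tilde\gamma(s)=\gamma(s+i\beta/2)$. For $f\in\mathfrak h_0$ and either sign, put

$$X_\pm=\int\gamma(s)\,W_\pm(f_{-s})\,ds,\qquad X_\pm^r=J\Big(\int\tilde\gamma(s)\,W_\pm(f_{-s})\,ds\Big)^*J .$$

The operator $X_\pm$ is entire analytic for the modular group, and $X_\pm^r=J\sigma^\mu_{i/2}(X_\pm)^*J$. By the formula for right multiplication [24, Sect. VIII.3],

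$$(X_\pm-X_\pm^r)\Lambda(B)=\Lambda([X_\pm,B]),\qquad B\in\mathfrak n. \tag{II.11}$$

We claim that

$$(X_\pm-X_\pm^r)\,e^{it\mathcal L}\to0\quad\text{strongly, as }t\to\pm\infty . \tag{II.12}$$

Conjugation by $e^{-it\mathcal L}$ replaces $f$ by $f_t$. By (II.5) and dominated convergence, it suffices to prove that $X_t^0-X_t^{0,r}\to0$ strongly. Here $X_t^0$ and $X_t^{0,r}$ are defined like $X_\pm$ and $X_\pm^r$, with $W(f_{t-s})$ in place of $W_\pm(f_{-s})$.

By uniqueness of the standard form [14], we may identify $\mathcal H_\mu$ with $\mathrm{HS}(\mathcal H_{el})\otimes\mathcal F$, and $J$ with the product of the two standard conjugations. Then $X_t^{0,r}$ acts only on $\mathcal F$. It belongs to $\mathfrak M_f'$ and satisfies $X_t^{0,r}\Omega=X_t^0\Omega$, by the free version of the right multiplication formula. Hence

$$(X_t^0-X_t^{0,r})W(f')\Omega=[X_t^0,W(f')]\Omega .$$

This tends to zero by the Weyl relations, because $\langle f_t,f'\rangle\to0$. The operators are uniformly bounded, so (II.12) follows.

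Now let $T$ be a weak limit point of $e^{it\mathcal L}$ as $t\to+\infty$. Then $T^*$ is a weak limit point as $t\to-\infty$, and (II.12) gives

$$(X_+-X_+^r)T=0,\qquad (X_--X_-^r)T^*=0 .$$

The operator $T$ is normal, since it lies in the abelian von Neumann algebra generated by $\mathcal L$. So the ranges of $T$ and $T^*$ have the same closure. Thus *both* operators $X_\pm-X_\pm^r$ vanish on the range of $T$.

Let $B\in\mathfrak n$. Along a subnet defining $T$, we may assume that $\tau_t(B)$ converges $\sigma$-weakly to some $B_\infty$. The map $\Lambda$ is closed for the $\sigma$-weak and weak topologies, so $B_\infty\in\mathfrak n$ and $\Lambda(B_\infty)=T\Lambda(B)$. By (II.11), $B_\infty$ commutes with $X_+$ and $X_-$. Letting $\gamma$ tend to a delta function, we obtain $B_\infty\in\mathfrak N$.

Lemma II.3 gives $B_\infty=0$, and hence $T=0$. This proves the assertion about $e^{it\mathcal L}$, for both signs of $t$. Every $\sigma$-weak limit point $B_\infty$ of $\tau_t(B)$ then satisfies $\Lambda(B_\infty)=0$, so it vanishes. ∎

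**Proof of Theorem I.1.** Choose $\zeta\in C_0^\infty(\mathbb R^{3N})$ with $0\le\zeta\le1$ and $\zeta=1$ on $\{|x|\le R\}$. Since $\mu$ is semifinite, there are operators $0\le B_l\le1$ with $\mu(B_l)<\infty$ and $B_l\to1$ strongly. We have

$$\|\zeta\psi_t\|^2\le\|(1-B_l)\zeta^2\psi_t\|+\|B_l\psi_t\| .$$

By (II.2), the first term is small for large $l$, uniformly in $t$. For fixed $l$, the second term tends to zero by Theorem II.4, applied to $B_l^2\in\mathfrak n$.

Thus $\tau_t(1-F_R)\to0$ strongly, which is (I.6). An invariant normal state would satisfy $\rho(1-F_R)=0$ for all $R$, which is impossible. The assertion about $\mathcal L$ is contained in Theorem II.4. ∎

## III. Technical Estimates

It remains to prove (II.1), (II.2), and (II.8). The first two follow from an inequality which limits the energy that the electrons can draw from thermal radiation.

**Lemma III.1.** *There is a constant $C$ with the following property. Let $X\in\mathfrak M$ with $\|X\|\le1$, and let $\|v\|=1$. Suppose that $Z=X(v\otimes\Omega)$ lies in $\mathcal D$ and in the form domain of $\log\langle x\rangle$. Then*

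$$\|pZ\|^2+\|\pi Z\|^2+\langle Z,|L_f|Z\rangle\le C\big(1+|\langle Z,LZ\rangle|+\langle Z,\log\langle x\rangle Z\rangle\big). \tag{III.1}$$

*Proof.* We may assume $Z\ne0$. Let $(v_n)$ be an orthonormal basis of $\mathcal H_{el}$. For $Y\in\mathfrak M$, apply (I.2) to the matrix elements $\langle v_n|YX|v\rangle\in\mathfrak M_f$. This gives

$$\|e^{-\beta L_f/2}YZ\|^2\le\sum_n\|Y^*(v_n\otimes\Omega)\|^2 . \tag{III.2}$$

Let $\mathbf A=\pi-p$. For each $x$, its components commute, because $\kappa$ is even. They are centered Gaussian variables in the state $\Omega$, with uniformly bounded covariance. Fix $\delta>0$ such that $\langle\Omega,e^{\delta|\mathbf A(x)|^2}\Omega\rangle\le2$ for all $x$. Set

$$\gamma=\min\Big(\frac12,\frac\delta{2\beta}\Big),\qquad h=\frac{\beta\gamma}8\,p^2+(3N+1)\log\langle x\rangle,$$

$$G=\beta L_f+h,\qquad \Theta=\delta\min(|\mathbf A|^2,l),\qquad l\ge0 .$$

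By the Golden–Thompson inequality, $\vartheta:=2\operatorname{Tr}e^{-h}$ is finite.

Let $\operatorname{Re}\theta=1/2$. Applying (III.2) to $Y=e^{-\theta h}e^{\theta\Theta}$, we obtain $\|e^{-\theta G}e^{\theta\Theta}Z\|^2\le\vartheta$. In particular, for $l=0$,

$$\|e^{-G/2}Z\|^2\le\vartheta . \tag{III.3}$$

For $\operatorname{Re}\theta=0$, the operator $e^{-\theta G}e^{\theta\Theta}$ is unitary. Apply the three-lines theorem to $\langle e^{-\bar\theta G}\xi,e^{\theta\Theta}Z\rangle$, where $\xi$ has bounded spectral support for $G$. By (III.3) we may then let $\xi\to Z$. This gives

$$|\langle e^{-\theta G}Z,e^{\theta\Theta}Z\rangle|\le\|Z\|^{2-2\theta}\vartheta^{\theta},\qquad 0\le\theta\le\tfrac12 .$$

Since $e^{-\theta G}\ge1-\theta G$, the left side is at least

$$\|Z\|^2-\theta\langle Z,GZ\rangle+\theta\langle Z,\Theta Z\rangle+o(\theta)\qquad(\theta\downarrow0).$$

Comparing the terms of first order in $\theta$, and then letting $l\to\infty$, we find

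$$\delta\|\mathbf AZ\|^2-\langle Z,(\beta L_f+h)Z\rangle\le\|Z\|^2\log\frac\vartheta{\|Z\|^2}\le\vartheta . \tag{III.4}$$

Next, we have the two lower bounds

$$\gamma\|\pi Z\|^2\ge\tfrac\gamma2\|pZ\|^2-\gamma\|\mathbf AZ\|^2,\qquad V\ge-\tfrac\gamma8p^2-C .$$

Together with (III.4), they yield

$$\beta\langle Z,LZ\rangle\ge\frac\beta2\|\pi Z\|^2+\frac{\beta\gamma}4\|pZ\|^2-(3N+1)\langle Z,\log\langle x\rangle Z\rangle-C .$$

This bounds the first two terms in (III.1).

It also bounds $\langle Z,L_fZ\rangle=\langle Z,(L-K)Z\rangle$ from above. The negative part of $\beta L_f$ is at most $h+e^{-G}$, since $h\ge0$ commutes with $L_f$. Its expectation is therefore controlled by (III.3). ∎

**Lemma III.2.** *Estimate (II.1) holds.*

*Proof.* We have $\psi_t=e^{-itL}e^{itL_f}(v\otimes\Omega)$, so Lemma III.1 applies by (I.4). Let $d(t)=\langle\psi_t,\langle x\rangle\psi_t\rangle$. Using bounded truncations of $\langle x\rangle$, we see that $d$ is finite and that $|d'(t)|\le2\|\pi\psi_t\|$.

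Conservation of $L$, Eq. (III.1), and Jensen's inequality give

$$\|\pi\psi_t\|^2\le C(1+\log d(t)).$$

Hence $|d'|\le C\sqrt d$, so $d(t)\le C\langle t\rangle^2$. The claim follows. ∎

**Lemma III.3.** *Property (II.2) holds.*

*Proof.* We may assume $|\zeta|\le1$ and $\|B_l\|\le1$. Let $Z_t=\zeta\psi_t$. The quantity

$$\langle Z_t,LZ_t\rangle=\operatorname{Re}\langle\zeta^2\psi_t,L\psi_t\rangle+\||\nabla\zeta|\psi_t\|^2$$

is bounded in $t$. So Lemma III.1 gives $\sup_t\langle Z_t,(h+|L_f|)Z_t\rangle<\infty$.

The projection $\Pi=1_{h\le E}$ has finite rank. For $\sigma>0$,

$$\sup_t\|Z_t-\Pi e^{-\sigma L_f^2}Z_t\|\le C(E^{-1/2}+\sigma^{1/4}).$$

Write $\Pi Z_t=\sum_nv_n\otimes X_{n,t}\Omega$, a finite sum with contractions $X_{n,t}\in\mathfrak M_f$.

For $X\in\mathfrak M_f$, we have $e^{-\sigma L_f^2}X\Omega=X_\sigma\Omega$, where $X_\sigma$ is a Gaussian average of $X$ over the free evolution. The element $X_\sigma$ is entire analytic. By the right multiplication formula, $X_\sigma\Omega=X'\Omega$ for some $X'\in\mathfrak M_f'$ with $\|X'\|\le C_\sigma\|X\|$. Since $B_l$ commutes with $X'$,

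$$\sup_t\|B_lZ_t\|\le C(E^{-1/2}+\sigma^{1/4})+C_\sigma\sum_n\|B_l(v_n\otimes\Omega)\| .$$

Now let $l\to\infty$, and then $E\to\infty$ and $\sigma\to0$. ∎

We turn to (II.8). A function $U\in L^1(\mathbb R;L^\infty(\mathbb R^3))$ is identified with the perturbation $\sum_jU(t,x_j)$. The Dyson series defines $S_U:=S_U(\infty,-\infty)\in\mathfrak M$ as an entire function of $U$. For real $U$ and $U'$,

$$\|S_U-S_{U'}\|\le N\|U-U'\|_{L^1L^\infty}. \tag{III.5}$$

If $U$ is smooth with bounded derivatives, the Dyson series for $\mathcal U_U(t,s)$ converges on $\mathcal D$ as well.

**Lemma III.4.** *For large $\omega$, let $Y_\omega(r)$, $s\le r\le t$, be either a perturbation (II.3) with $|u_f|\le C$, or a smooth real potential bounded by $C\omega$. Let $0\ne\xi\in\mathbb R^{3N}$, $\theta\in\mathbb R$, and $g\in C([s,t];\mathcal H)$. Then*

$$\lim_{\omega\to\infty}\int_s^t\mathcal U_{Y_\omega}(t,r)\,e^{i\omega(\xi\cdot x-\theta r)}g(r)\,dr=0 .$$

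*Proof.* By unitarity and density, we may assume $g\in C^1([s,t];\mathcal D)$. Let $g_\omega=e^{i\omega(\xi\cdot x-\theta r)}g$. Then

$$(i\partial_r-L-Y_\omega)g_\omega=-\omega^2|\xi|^2g_\omega+O(\omega).$$

Applying $\mathcal U_{Y_\omega}(t,r)$ to the left side gives $i\partial_r(\mathcal U_{Y_\omega}(t,r)g_\omega)$, whose integral is bounded in $\omega$. The integral in the lemma is therefore $O(\omega^{-1})$. ∎

We call a finite sum of terms $e^{i\omega(\xi\cdot x-\theta r)}g(r)$ of this kind *oscillating*.

**Lemma III.5.** *Let $U(t,y)=\int\hat U(\nu,q)e^{i(q\cdot y-\nu t)}\,d\nu\,dq$ be real, with $\hat U\in C_0^\infty(\{|\nu|<|q|\})$. Then $S_{\chi^2U}\in\mathfrak A$.*

*Proof.* Let $dn$ be the normalized measure on $S^2$, and define

$$\mathcal R\phi(t,y)=\int\phi(n,y-nt)\,dn .$$

Since $\int\langle y-nt\rangle^{-4}dn\le C\langle t\rangle^{-2}$, we have

$$\|\mathcal R\phi\|_{L^1L^\infty}\le C\sup_{n,y}\langle y\rangle^4|\phi(n,y)|. \tag{III.6}$$

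We first show that $S_{\chi^2\mathcal R\phi}\in\mathfrak A$ for

$$\phi(n,y)=\frac1I\sum_{i=1}^Iw_i(n)^2g_i(y)^2 . \tag{III.7}$$

Here the $w_i$ are real and continuous, and the $g_i(y)=\int\hat g_i(q)e^{iq\cdot y}dq$ are real, with $\hat g_i\in C_0^\infty$.

*Random beams.* Choose unit vectors $\epsilon_n\perp n$, measurably in $n$, and define

$$u^\omega_{n,i}(t,y)=\sqrt2\,w_i(n)\operatorname{Re}\int\hat g_i(q)\,P(\omega n+q)\epsilon_n\,e^{i(\omega n+q)\cdot y-i|\omega n+q|t}\,dq . \tag{III.8}$$

These waves are uniformly bounded. For $t$ in a bounded interval, and uniformly in $y$,

$$u^\omega_{n,i}(t,y)=\sqrt2\,w_i(n)\,g_i(y-nt)\cos\big(\omega(n\cdot y-t)\big)\,\epsilon_n+O(\omega^{-1}). \tag{III.9}$$

Let $n_l\in S^2$, $i_l\in\{1,\dots,I\}$, and $\sigma_l=\pm1$, for $l=1,\dots,\ell$, be independent and uniformly distributed. For large $\omega$, Eq. (I.5) provides a random $f\in\mathfrak h_0$ with

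$$u_f=\ell^{-1/2}\sum_{l=1}^\ell\sigma_l\,u^\omega_{n_l,i_l}.$$

The expectation $\mathbb E\,[W_+(f)^*W_-(f)]$ is a contraction in $\mathfrak A$.

*Large times.* Because of the random signs,

$$\mathbb E|u_f|^2=\mathbb E|u^\omega_{n_1,i_1}|^2,\qquad \mathbb E|u_f|^4\le3\,\mathbb E|u^\omega_{n_1,i_1}|^4\le C\,\mathbb E|u^\omega_{n_1,i_1}|^2 .$$

By Lemma B.1, the expectation of the left side of (II.6) obeys the bound (II.6) for large $|t|$, uniformly in $\ell$ and in large $\omega$. Let $\psi,\psi'$ belong to the total set of vectors $B'(v\otimes\Omega)$. Then (II.1), (II.4), and (II.7) give

$$\mathbb E\,\big|\big\langle\psi',\big(W_+(f)^*W_-(f)-S_{Y_f}(T,-T)\big)\psi\big\rangle\big|\le C\int_T^\infty m(t)\sqrt{\log(2+t)}\,dt , \tag{III.10}$$

with $C$ independent of $\ell$ and $\omega$.

*Bounded times.* Fix $T$ and $\ell$, and let

$$U_\ell(t,y)=\chi(y)^2\,\ell^{-1}\sum_lw_{i_l}(n_l)^2\,g_{i_l}(y-n_lt)^2 .$$

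Almost surely, $n_l\ne\pm n_{l'}$ for $l\ne l'$. Insert (III.9) into (II.3). For $\psi\in\mathcal D$, the vector

$$(Y_f(r)-U_\ell(r))\,\mathcal U_{U_\ell}(r,-T)\psi$$

is then oscillating, up to $O(\omega^{-1})$. Indeed, the terms linear in $u_f$ have wave vectors $\pm\omega n_l$. The terms in $|u_f|^2$ have wave vectors $\omega(\pm n_l\pm n_{l'})$, and those with wave vector zero give exactly $U_\ell$.

Duhamel's formula and Lemma III.4 show that $S_{Y_f}(T,-T)\to S_{U_\ell}(T,-T)$ strongly, almost surely, as $\omega\to\infty$. Furthermore,

$$\sup_{t,y}\mathbb E\,|U_\ell-\chi^2\mathcal R\phi|^2\le C/\ell .$$

By Duhamel's formula again, $\mathbb E\,S_{U_\ell}(T,-T)\to S_{\chi^2\mathcal R\phi}(T,-T)$ strongly as $\ell\to\infty$.

Let $\omega\to\infty$, then $\ell\to\infty$, and then $T\to\infty$, using (III.10). It follows that $S_{\chi^2\mathcal R\phi}$ lies in the weak closure of $\mathfrak A$, and hence in $\mathfrak A$.

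*Signed potentials.* The functions (III.7) form a convex cone. For $\phi_1,\phi_2$ in this cone, the entire function $s\mapsto S_{\chi^2\mathcal R(\phi_1+s\phi_2)}$ takes values in $\mathfrak A$ for $s\ge0$, and therefore for all $s$. The conclusion thus extends to the real span of the cone.

This span contains all products $w(n)g_1(y)g_2(y)$. Its closure in the norm in (III.6) contains every continuous map from $S^2$ to the real Schwartz functions. By (III.5), the conclusion extends to these maps.

Finally, $n\cdot q$ is uniformly distributed on $[-|q|,|q|]$. So the given $U$ equals $\mathcal R\phi$ for

$$\phi(n,y)=\int2|q|\,\hat U(n\cdot q,q)\,e^{iq\cdot y}\,dq . \qquad ∎$$

**Lemma III.6.** *Property (II.8) holds.*

*Proof.* Let $b\in C_0^\infty(\mathbb R\times\mathbb R^3)$ be real, and put

$$U_\omega(t,y)=\omega\,b(t,y)\cos(\omega y^1).$$

Cut off the Fourier transform of $b/\chi^2$ smoothly and evenly to $\{|(\nu,q)|\le\omega/4\}$. This changes $U_\omega$ by $o(1)$ in $L^1L^\infty$, and the resulting potential is of the form covered by Lemma III.5. By (III.5), the norm distance from $S_{U_\omega}$ to $\mathfrak A$ tends to zero.

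We claim that $S_{U_\omega}\to S_U$ strongly, where $U=-b^2/2$. Let $\varphi_r=\mathcal U_U(r,s)\varphi$ with $\varphi\in\mathcal D$. Write $b_j=b(r,x_j)$ and

$$c=\sum_jb_j\cos(\omega x_j^1),\qquad \varphi_r^\omega=(1-\omega^{-1}c)\,\varphi_r .$$

The perturbation $U_\omega$ is multiplication by $\omega c$. Using $[L,c]=-\Delta c-2i\nabla c\cdot\pi$, we see that the terms of order $\omega$ cancel, and

$$(i\partial_r-L-\omega c)\varphi_r^\omega=\Big(c^2-\tfrac12\sum_jb_j^2\Big)\varphi_r+2\sum_j\sin(\omega x_j^1)\big(\partial_1b_j+i\,b_j\pi_j^1\big)\varphi_r+O(\omega^{-1}).$$

Both displayed terms on the right are oscillating. Duhamel's formula and Lemma III.4, on a time interval containing the support of $b$, prove the claim.

Thus $S_{-sb^2}\in\mathfrak A$ for all $s\ge0$. Differentiation at $s=0$ gives

$$\int\tau_t\Big(\sum_jb(t,x_j)^2\Big)dt\in\mathfrak A .$$

Take $b=\eta(t)b_0(y)$, and let $\eta^2$ tend to a delta function. We obtain $\sum_jb_0(x_j)^2\in\mathfrak A$. Every real test function is a difference of two squares of test functions, so (II.8) follows. ∎

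## Appendix A. Construction of the Dynamics

**Theorem A.1.** *Under Hypotheses 1–2, the assertions of Section I.1.4 hold.*

*Proof.* The form factor of $A(y)$ in $\mathfrak h\oplus\mathfrak h$ is $O(|k|^{-1})$ near $k=0$ and decays rapidly at infinity. It is therefore square integrable, uniformly in $y$. The same is true after multiplication by powers of $\langle k\rangle$ or differentiation in $y$. The standard bounds on creation and annihilation operators give

$$\|(K-p^2)\psi\|\le\varepsilon\|p^2\psi\|+C_\varepsilon\|(M_f+1)\psi\|$$

for every $\varepsilon>0$. By the Kato–Rellich theorem, $M=K+cM_f+c'\ge1$ is selfadjoint on $\mathcal D$ for sufficiently large constants $c$ and $c'$.

We have $\|L\psi\|\le C\|M\psi\|$. Moreover,

$$[L,M]=[L_f,K]+c\,[K,M_f]$$

is a sum of symmetrized products of a component of $\pi$ with a field operator. It is bounded by a multiple of $M$, both as an operator and as a form. By Nelson's commutator theorem [20, Thm. X.37], these bounds imply that $L$ is essentially selfadjoint on $\mathcal D$. Operator monotonicity of the square root gives the inequality in (I.4).

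For $M_\varepsilon=M(1+\varepsilon M)^{-1}$, we have $\|[L,M_\varepsilon]\psi\|\le C\|M_\varepsilon\psi\|$, uniformly in $\varepsilon$. As in [10], Gronwall's lemma yields

$$\|Me^{itL}\psi\|\le e^{C|t|}\|M\psi\| .$$

So $e^{itL}$ is a locally bounded, weakly continuous group on $\mathcal D$, and hence it is strongly continuous there.

Finally, $W'(f)$ preserves $\mathcal D$ and commutes with $K$ on $\mathcal D$. Differentiation shows that $e^{itL}e^{-itL_f}W'(f)e^{itL_f}e^{-itL}$ is independent of $t$. Therefore $e^{itL}e^{-itL_f}\in\mathfrak M''=\mathfrak M$. ∎

## Appendix B. Decay of Beams Averaged over Directions

**Lemma B.1.** *There are constants $T_0,\omega_0,C$ such that the waves (III.8) obey*

$$\sup_y\ \big(\chi(y)+|\nabla\chi(y)|\big)^2\int|u^\omega_{n,i}(t,y)|^2\,dn\le C\,m(t)^2,\qquad |t|\ge T_0,\quad\omega\ge\omega_0 .$$

*Proof.* On a fixed ball containing the support of $\hat g_i$, write

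$$|\omega n+q|=\omega+n\cdot q+\omega^{-1}r(q).$$

Then $r(q)=\frac12|q_\perp|^2+O(\omega^{-1})$ in every $C^l$ norm, uniformly in $n$, where $q_\perp\perp n$. Put $z=y-nt$ and $\vartheta=1+|t|/\omega$. We have

$$|u^\omega_{n,i}(t,y)|\le\Big|\int c(q)\,e^{iq\cdot z-i(t/\omega)r(q)}\,dq\Big| ,$$

where $c$ ranges over a bounded set of test functions.

Stationary phase in the two variables $q_\perp$ bounds this by $C\vartheta^{-1}$. If $|z|\ge C_1\vartheta$, with $C_1$ large, the phase is nonstationary, and integration by parts gives the bound $C|z|^{-4}$. The set $\{n:|y-nt|\le C_1\vartheta\}$ has measure at most $C\vartheta^2t^{-2}$. Consequently,

$$\int|u^\omega_{n,i}(t,y)|^2dn\le C\vartheta^{-2}\cdot\vartheta^2t^{-2}+C\int\langle y-nt\rangle^{-4}dn\le Ct^{-2}.$$

For $|y|\ge|t|/2$, Hypothesis 2 supplies the logarithmic factor. For $|y|\le|t|/2$, we have $|z|\ge|t|/2\ge C_1\vartheta$ once $T_0$ and $\omega_0$ are large, and then $|u^\omega_{n,i}|\le C|t|^{-4}$. ∎
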